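\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\itshape}{\par\medskip}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\cH}{\mathcal H}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Rv}{R_{\mathrm{vir}}}
\newcommand{\Rm}{R_{\mathrm{May}}}

\title{Zeros of chromatic polynomials and the radius of the virial expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the virial series of every classical gas with a repulsive pair potential converges for all complex densities $|\rho|<4/(9C)$, where $C$ is twice the second virial coefficient. Earlier general bounds stayed below $0.24/C$. The new radius exceeds $1/(\ex C)$, the optimal general radius of the Mayer series. This establishes Groeneveld's conjecture in its worst-case form, and in its full form for hard spheres in high dimension and for bounded potentials at high temperature.

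We obtain the virial coefficients as limits of power sums of chromatic roots, and we control these roots through a deletion--contraction induction. We show that the chromatic roots of a graph of maximum degree $\Delta$ satisfy $|q-1|<2.25\Delta$, improving the bound $|q|\le 4.25\Delta$ of Bencs and Regts. This also gives a deterministic approximation scheme outside that disc.
\end{abstract}

\section{Introduction}

The complex zeros of a partition function decide how far its logarithm can be computed from a power series. Two such series describe the pressure of a classical gas: the \emph{Mayer series} in the activity and the \emph{virial series} in the density. For repulsive interactions, the optimal general radius of convergence of the first has been known since the 1960s. The second is expected to behave at least as well, but the bounds proved for it have been worse. This article shows that the worst-case radius of the virial series is in fact the larger of the two.

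A \emph{repulsive potential} is an even measurable function $\phi\colon\mathbb R^d\to[0,\infty]$ such that
\[
W=1-\ex^{-\phi}\qquad\text{satisfies}\qquad 0<C:=\int_{\mathbb R^d}W(x)\,dx<\infty .
\]
For example, \emph{hard spheres} are the case where $W$ is the indicator of the unit ball. For a connected simple graph $\gamma$ on $[k]=\{1,\dots,k\}$, write $|\gamma|$ for its number of edges and let
\[
I(\gamma)=\int\prod_{ij\in E(\gamma)}W(x_i-x_j)\,dx_2\cdots dx_k,\qquad x_1=0 .
\]
Call $\gamma$ \emph{irreducible} if it is a single edge or is $2$-connected. The Mayer series is $\sum_{k\ge1}b_k\lambda^k$ and the virial series is $\rho+\sum_{k\ge2}v_k\rho^k$, where
\[
b_k=\frac1{k!}\sum_{\substack{\gamma\text{ on }[k]\\ \text{connected}}}(-1)^{|\gamma|}I(\gamma),
\qquad
v_k=-\frac{k-1}{k!}\sum_{\substack{\gamma\text{ on }[k]\\ \text{irreducible}}}(-1)^{|\gamma|}I(\gamma).
\]
Denote their radii of convergence by $\Rm$ and $\Rv$.

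Every repulsive potential has $\Rm\ge1/(\ex C)$, and the constant $1/\ex$ cannot be improved \cite{Gro62,Pen,Rue}. A conjecture commonly attributed to Groeneveld asserts that $\Rv\ge\Rm$ for repulsive potentials. To our knowledge, even its worst-case form, that $\Rv\ge1/(\ex C)$ always holds, has remained open. Our first theorem settles this.

\begin{theorem}\label{thm:virial}
For every repulsive potential and every $k\ge1$ we have $|v_{k+1}|\le(9C/4)^k$. In particular, $\Rv\ge4/(9C)>1/(\ex C)$.
\end{theorem}

The gap between $4/9$ and $1/\ex$ yields the conjecture itself in two standard regimes.

\begin{theorem}\label{thm:groeneveld}
We have $\Rv>\Rm$ for hard spheres in all sufficiently large dimensions. The same holds for $\phi/T$, for every bounded repulsive potential $\phi$ and all sufficiently large temperatures $T$.
\end{theorem}

Both results rest on a theorem about graphs. The \emph{chromatic polynomial} $P(G,q)$ counts the proper $q$-colourings of $G$ when $q$ is a positive integer. Its complex zeros are the \emph{chromatic roots} of $G$.

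\begin{theorem}\label{thm:roots}
Let $G$ be a loopless graph of maximum degree at most $\Delta\ge1$. Every chromatic root $q$ of $G$ satisfies $|q-1|<\frac94\Delta$.
\end{theorem}

The zero-free region also has an algorithmic consequence. An \emph{FPTAS} for a non-zero complex quantity $P$ is a deterministic algorithm that outputs $P\ex^{\eta}$ for some $|\eta|\le\varepsilon$, in time polynomial in the input size and $1/\varepsilon$.

\begin{theorem}\label{thm:fptas}
Fix $\Delta\ge1$ and $q\in\mathbb Q[i]$ with $|q-1|>\frac94\Delta$. Then $P(G,q)$ admits an FPTAS on simple graphs of maximum degree at most $\Delta$.
\end{theorem}

\subsection{Methodology}

Our approach resembles in outline the method of Casel, Fischbeck, Friedrich, G\"obel and Lagodzinski \cite{CFFGL} for Holant polynomials. They divide by the weight of a ground state and regard the connected edge sets that deviate from it as polymers. They then prove that the polymer partition function has no zeros, and recover its logarithm from small clusters. Such a polymer model also describes the Holant polynomial of flows, which is a normalised chromatic polynomial.

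\paragraph{Zeros.}
In this model every polymer with a bridge has weight zero. Deleting a vertex therefore changes the partition function only at second order in $\Delta/|q-1|$. In \cite{CFFGL} zeros are excluded by the Koteck\'y--Preiss condition \cite{KP}, which sees only the moduli of the polymer weights. We replace it by an induction that keeps more of the cancellation.

The difficulty is that identifying vertices leaves the class of bounded-degree graphs, and outside this class the partition function can vanish. We therefore admit any number of vertices of unbounded degree, called \emph{hubs}. For graphs with hubs we prove only upper bounds, always measured against a bounded-degree subgraph. Linear bounds on a large family of constrained partition functions are familiar from the Kirkwood--Salsburg equations \cite{Rue}. Our gain comes from also bounding the \emph{change} caused by identifying a vertex with a hub.

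\paragraph{Clusters.}
The logarithm of the chromatic polynomial is a sum over irreducible subgraphs. Truncating this sum gives the algorithm. When the graph is sampled from the kernel $W$, the dominant terms of the same sum are the virial coefficients. This step is close in spirit to the canonical cluster expansion of Pulvirenti and Tsagkarogiannis \cite{PT}.

\subsection{Related literature and discussion of our results}

\paragraph{The virial expansion.}
Lebowitz and Penrose \cite{LP} proved $\Rv\ge0.144/C$ for repulsive potentials. Groeneveld \cite{Gro67} raised the constant to about $0.232$, and Ramawadh and Tate \cite{RT} rederived his bound using tree partition schemes. Jansen, Kuna and Tsagkarogiannis \cite{JKT} treated inhomogeneous systems. All earlier constants known to us that hold for every repulsive potential are below $0.24$. Michelen and Perkins \cite{MP} proved analyticity of the pressure for positive activities below $\ex/C$. Their result concerns a neighbourhood of a real interval and does not give a disc of convergence in the density.

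\paragraph{Chromatic roots.}
Sokal \cite{Sok} proved the first linear bound, $|q|\le7.97\Delta$. The constant was lowered to $6.91$ by Fern\'andez and Procacci \cite{FP}, to $5.94$ by Jenssen, Patel and Regts \cite{JPR}, and to $4.25$ by Bencs and Regts \cite{BR}. The last two papers are the closest to ours. They also argue by induction on ratios of partition functions, which they estimate by generating functions of trees. Bencs and Regts further obtain $3.60$ for graphs of large girth and $3.81$ for claw-free graphs; see also \cite{FiP}. Our constant $2.25$ is below all of these and needs no structural assumption.

\paragraph{Algorithms.}
The passage from zero-free regions to algorithms is due to Barvinok \cite{Bar} and to Patel and Regts \cite{PR}. For positive integers $q$, approximation schemes are already known below $2\Delta$; see for example \cite{BBR}. Theorem~\ref{thm:fptas} is of interest at the remaining values of $q$.

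\paragraph{What remains open.}
We do not prove $\Rv\ge\Rm$ for every individual potential, and we do not claim that $9/4$ is optimal. Royle conjectured that complete bipartite graphs are extremal for Theorem~\ref{thm:roots} when $\Delta\ge4$, which would make the optimal constant about $1.599$; see \cite{RS}. Sokal's conjecture that no chromatic root has real part above $\Delta$ (see \cite{Jac}) is also not settled here.

\section{Colourings as polymer models}

Multigraphs may have loops and parallel edges. For distinct vertices $u,v$ of a multigraph $H$, we write $H+uv$ for the result of adding one edge between them. We write $H/uv$ for the result of identifying them and keeping all edges, so that edges between $u$ and $v$ become loops.

Fix $q\in\mathbb C\setminus\{0,1\}$ and define
\[
\tau=-\frac1{q-1},\qquad Z(H)=\frac{P(H,q)}{q^{|V(H)|}(1-1/q)^{|E(H)|}} .
\]
Edgeless graphs, including the empty graph, have $Z=1$. Isolated vertices do not affect $Z$, and $Z(H)=0$ if $H$ has a loop.

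To see the polymer model, let $q\ge2$ be an integer and $\omega=\ex^{2\pi i/q}$. For $a,b\in\mathbb Z_q$,
\[
\frac q{q-1}\,\mathbf 1[a\ne b]=1+\tau\sum_{j=1}^{q-1}\omega^{j(a-b)} .
\]
Multiply over the edges and average over all colour assignments. This expresses $Z(H)$ as a sum over the $\mathbb Z_q$-flows of $H$, with a factor $\tau$ for each edge of non-zero flow. It is a Holant polynomial whose ground state is the zero flow. Grouping flows by the components of their support, as in \cite{CFFGL}, gives
\[
Z(H)=\sum_{\Gamma}\prod_{\gamma\in\Gamma}\tau^{|\gamma|}\,\mathrm{Fl}(\gamma,q).
\]
Here $\Gamma$ ranges over families of vertex-disjoint connected subgraphs with at least one edge, and $\mathrm{Fl}$ is the flow polynomial. Both sides are rational in $q$, so the identity holds for complex $q$. Polymers with a bridge have $\mathrm{Fl}=0$. We use the resulting cancellation in the following recursive form.

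\begin{lemma}\label{lem:identities}
Let $H$ be a multigraph.
\begin{enumerate}
\item For distinct vertices $u,v$,
\begin{equation}\label{eq:edge}
Z(H+uv)=Z(H)+\tau\bigl(Z(H/uv)-Z(H)\bigr).
\end{equation}
In particular, if $u$ and $v$ are already adjacent then $Z(H+uv)=(1-\tau)Z(H)$.
\item Suppose that the edges at $w$ are $wu_1,\dots,wu_r$, where $w,u_1,\dots,u_r$ are distinct. Let $Q_j=(H-w)+u_ju_1+\dots+u_ju_{j-1}$. Then
\begin{equation}\label{eq:vertex}
Z(H)-Z(H-w)=\tau\sum_{j=1}^r(1-\tau)^{r-j}\bigl(Z(Q_j)-Z(H-w)\bigr).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Normalising $P(H+uv,q)=P(H,q)-P(H/uv,q)$ gives
\[
Z(H+uv)=\tfrac q{q-1}Z(H)-\tfrac1{q-1}Z(H/uv),
\]
which is \eqref{eq:edge}. If $u$ and $v$ are adjacent, then $H/uv$ has a loop.

For the second part, let $H_j$ be $H$ without the edges $wu_{j+1},\dots,wu_r$. Then $Z(H_0)=Z(H-w)$ and $H_{j-1}/wu_j=Q_j$. By \eqref{eq:edge},
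\[
Z(H_j)-Z(H_0)=(1-\tau)\bigl(Z(H_{j-1})-Z(H_0)\bigr)+\tau\bigl(Z(Q_j)-Z(H_0)\bigr).
\]
Solving this recurrence gives \eqref{eq:vertex}.
\end{proof}

We next describe the logarithm. For a simple graph $G$, let $p_k(G)$ be the sum of the $k$-th powers of its chromatic roots, counted with multiplicity. The following expansion is classical; see Biggs \cite{Big}, and Ab\'ert and Hubai \cite{AH} for power sums as subgraph counts. We include a proof since we need its leading terms.

\begin{lemma}\label{lem:clusters}
For every irreducible graph $\gamma$ there is a formal power series
\[
\psi_\gamma(x)=(-1)^{|\gamma|}x^{|V(\gamma)|-1}+O\bigl(x^{|V(\gamma)|}\bigr),
\]
depending only on the isomorphism type of $\gamma$, such that for every simple graph $G$,
\[
-\sum_{k\ge1}\frac{p_k(G)}k\,x^k=\sum_{\gamma\subseteq G\text{ irreducible}}\psi_\gamma(x).
\]
\end{lemma}
\begin{proof}
For $A\subseteq E(G)$, let $\rk(A)$ be the dimension of the span of the vectors $\mathbf e_u-\mathbf e_v$ with $uv\in A$. Put $F_A(x)=\sum_{A'\subseteq A}(-1)^{|A'|}x^{\rk(A')}$. Inclusion--exclusion gives $F_{E(G)}(x)=x^{|V(G)|}P(G,1/x)$, so the left-hand side of the claimed identity is $\log F_{E(G)}$. For any edge set $\gamma$ define
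\begin{equation}\label{eq:psi}
\psi_\gamma=\sum_{A\subseteq\gamma}(-1)^{|\gamma\setminus A|}\log F_A .
\end{equation}
M\"obius inversion gives $\log F_{E(G)}=\sum_{\gamma\subseteq E(G)}\psi_\gamma$, and $\psi_\emptyset=0$.

A non-empty edge set that is not irreducible splits into non-empty sets $\gamma_1,\gamma_2$ with at most one common vertex. Then $\log F_A=\log F_{A\cap\gamma_1}+\log F_{A\cap\gamma_2}$ for all $A\subseteq\gamma$, so \eqref{eq:psi} vanishes.

Now let $\gamma$ be irreducible. Expanding the logarithms in \eqref{eq:psi} gives
\[
\psi_\gamma=\sum_{j\ge1}\frac{(-1)^{j-1}}j\sum_{\substack{A_1,\dots,A_j\ne\emptyset\\A_1\cup\dots\cup A_j=\gamma}}\ \prod_{i=1}^j(-1)^{|A_i|}x^{\rk(A_i)} .
\]
Each term has $\sum_i\rk(A_i)\ge\rk(\gamma)=|V(\gamma)|-1$. Equality means that the spans of the $A_i$ form a direct sum. In that case the $A_i$ are disjoint and no cycle meets two of them. Any two distinct edges of $\gamma$ lie on a common cycle, so equality forces $j=1$.
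\end{proof}

\section{A zero-free region}

Throughout this section fix an integer $\Delta\ge1$ and $q\in\mathbb C$ with $|q-1|\ge\frac94\Delta$. Put
\[
t=\frac4{9\Delta},\qquad K=\frac{11}{10},
\]
so that $|\tau|\le t$ and $|1-\tau|\le\ex^t$. The induction uses three functions of $\alpha,\beta\ge0$:
\begin{align*}
g(\alpha)&=\int_0^\alpha\ex^{\alpha-s}(\ex^{Ks}-1)\,ds=10\ex^{K\alpha}-11\ex^\alpha+1,\\
D(\alpha,\beta)&=\ex^{K(\beta-t)}\bigl(1-g(\alpha+t)\bigr),\\
U(\alpha,\beta)&=2\ex^{K\alpha+2\beta}-\ex^{K\alpha+\beta}-\ex^\beta+2\ex^\beta g(\alpha).
\end{align*}
All numerical work is contained in the next lemma.

\begin{lemma}\label{lem:numbers}
The function $g$ is increasing and $g(4/9)<0.15$. If $\alpha,\beta\ge0$ and $\alpha+\beta+t\le4/9$, then
\[
\ex^{K\alpha+2\beta}\le2D(\alpha,\beta)\qquad\text{and}\qquad U(\alpha,\beta)\le K\,D(\alpha,\beta).
\]
\end{lemma}
\begin{proof}
For $s\ge0$ we have $g(s)\ge0$, $g'(s)=11(\ex^{1.1s}-\ex^s)\ge0$, and
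\[
g''(s)=12.1\ex^{1.1s}-11\ex^s\ge1.1\ex^{1.1s}.
\]
From $\ex^{22/45}<1.63051$ and $\ex^{4/9}>1.55962$ we get $g(4/9)<0.15$. The first inequality follows from
\[
\frac{\ex^{K\alpha+2\beta}}{D(\alpha,\beta)}=\frac{\ex^{K(\alpha+t)+0.9\beta}}{1-g(\alpha+t)}\le\frac{1.631}{0.85}<2 .
\]

For the second, the derivative of $\ex^{-Ks}g(s)$ is $1.1(\ex^{-0.1s}-\ex^{-1.1s})\ge0$. Hence $\ex^{-Ks}U(s,\beta)$ is non-decreasing in $s$, and it is non-negative. Let $s=4/9-\beta\ge\alpha+t$. Then $U(\alpha,\beta)\le\ex^{-Kt}U(s,\beta)$ and $g(\alpha+t)\le g(s)$. It therefore suffices to show that
\[
\Psi(s):=\ex^{-K(4/9-s)}\,U(s,\tfrac49-s)+Kg(s)\le K\qquad\text{for }0\le s\le\tfrac49 .
\]
Written out,
\[
\Psi(s)=2\ex^{0.4+0.2s}+\ex^{-2/45}\Bigl[2\ex^{0.1s}g(s)-\ex^{1.2s}-\ex^{0.1s}\Bigr]+1.1\,g(s).
\]
The second derivative of the bracket is at least $2.2\ex^{1.2s}-1.44\ex^{1.2s}-0.01\ex^{0.1s}>0$. So $\Psi$ is convex and we need only check the endpoints:
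\begin{align*}
\Psi(0)&=2(\ex^{0.4}-\ex^{-2/45})<2(1.492-0.955)<1.1,\\
\Psi(4/9)&=\ex^{22/45}-1+3.1\,g(4/9)<0.631+0.465<1.1 .\qedhere
\end{align*}
\end{proof}

\subsection{Graphs with hubs}

\begin{definition}
A \emph{configuration} $\cH=(H,S,G)$ consists of a multigraph $H$, a set $S\subseteq V(H)$ of \emph{hubs}, and a simple subgraph $G$ of $H$ of maximum degree at most $\Delta$, called the \emph{base}. Vertices outside $S$ are \emph{ordinary}. We require the following.
\begin{enumerate}
\item Every ordinary vertex has degree at most $\Delta$ in $H$.
\item The base contains every ordinary vertex, every edge with no end in $S$, and at most one hub.
\end{enumerate}
An ordinary vertex is \emph{free} if its degree in $H$ is at most $\Delta-1$. An edge outside the base is \emph{light} if it has an ordinary end, and \emph{heavy} otherwise. If there are $m_1$ light and $m_2$ heavy edges, the \emph{weight} of $\cH$ is
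\[
N(\cH)=\ex^{Ktm_1+2tm_2}\,|Z(G)| .
\]
\end{definition}

An ordinary vertex $w$ can be deleted, or \emph{promoted} to a hub. Both operations give configurations:
\[
\cH-w=(H-w,\,S,\,G-w),\qquad \cH^w=(H,\,S\cup\{w\},\,G-w).
\]
We will prove the following three statements for every $n\ge0$.

\begin{itemize}
\item[$(\mathrm A_n)$] Every configuration with at most $n$ ordinary vertices satisfies $|Z(H)|\le N(\cH)$.
\item[$(\mathrm B_n)$] For every such configuration, every hub $c$ and every vertex $w\ne c$,
\[
|Z(H/cw)-Z(H)|\le\begin{cases}2N(\cH)&\text{if $w$ is a hub,}\\ KN(\cH)&\text{if $w$ is free.}\end{cases}
\]
\item[$(\mathrm R_n)$] For every simple graph $G$ with at most $n+1$ vertices and maximum degree at most $\Delta$, and every $w\in V(G)$,
\[
|Z(G)-Z(G-w)|\le g(t\deg_G w)\,|Z(G-w)| .
\]
\end{itemize}

We first record one consequence of $(\mathrm B_n)$ and one of $(\mathrm R_n)$.

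\begin{lemma}\label{lem:star}
Assume $(\mathrm B_n)$. Let $\cH$ have at most $n$ ordinary vertices and let $c$ be a hub. Let $u_1,\dots,u_r$ be distinct vertices other than $c$, of which $\ell$ are free and the remaining $h$ are hubs. Then
\[
|Z(H+cu_1+\dots+cu_r)-Z(H)|\le(\ex^{Kt\ell+2th}-1)\,N(\cH).
\]
\end{lemma}
\begin{proof}
Add the edges one at a time, outside the base, and let $\cH_j$ be the result after $j$ steps. Each free vertex receives at most one edge, so every $\cH_j$ is a configuration. Let $\kappa_j=K$ if $u_j$ is free in $\cH$, in which case it is still free in $\cH_{j-1}$. Let $\kappa_j=2$ if $u_j$ is a hub. By \eqref{eq:edge} and $(\mathrm B_n)$, step $j$ changes $Z$ by at most
\[
t\kappa_jN(\cH_{j-1})\le(\ex^{t\kappa_j}-1)N(\cH_{j-1})=N(\cH_j)-N(\cH_{j-1}).
\]
Summing over $j$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:promotion}
Assume $(\mathrm R_n)$. Let $\cH$ have at most $n$ ordinary vertices, and let $w$ be a free vertex with $\ell$ edges to ordinary vertices and $h$ edges to hubs. Then
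\[
N(\cH)\ge D(t\ell,th)\,N(\cH-w)\qquad\text{and}\qquad N(\cH^w)\le2N(\cH).
\]
\end{lemma}
\begin{proof}
Since $w$ is free, $t\ell+th+t\le t\Delta=4/9$. The base is simple and contains at most one hub. Hence at least $h-1$ edges at $w$ are light, $\deg_Gw\le\ell+1$, and $G$ has at most $n+1$ vertices. By $(\mathrm R_n)$,
\[
|Z(G)|\ge\bigl(1-g(t\ell+t)\bigr)|Z(G-w)|,
\]
and the first inequality follows.

In $\cH^w$ there are $\ell$ light and $h$ heavy edges at $w$. So $N(\cH^w)=\ex^{Kt\ell+2th}N(\cH-w)$, and the second inequality follows from the first and Lemma~\ref{lem:numbers}.
\end{proof}

\subsection{The induction}

\begin{lemma}\label{lem:induction}
The statements $(\mathrm A_n)$, $(\mathrm B_n)$ and $(\mathrm R_n)$ hold for all $n\ge0$.
\end{lemma}
\begin{proof}
Fix $n\ge0$ and, if $n\ge1$, assume all three statements for $n-1$.

\medskip\noindent\emph{Proof of $(\mathrm R_n)$.}
If $w$ is isolated there is nothing to prove, which covers $n=0$. Otherwise let $u_1,\dots,u_r$ be the neighbours of $w$, and define $Q_j$ as in Lemma~\ref{lem:identities} with $H=G$. The configuration $(G-w,\{u_j\},G-w)$ has at most $n-1$ ordinary vertices and weight $|Z(G-w)|$. In it the vertices $u_1,\dots,u_{j-1}$ are free. Lemma~\ref{lem:star} gives
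\[
|Z(Q_j)-Z(G-w)|\le(\ex^{Kt(j-1)}-1)\,|Z(G-w)| .
\]
Now $(\mathrm R_n)$ follows from \eqref{eq:vertex}, because
\[
\sum_{j=1}^rt\,\ex^{t(r-j)}(\ex^{Kt(j-1)}-1)\le\sum_{j=1}^r\int_{t(j-1)}^{tj}\ex^{tr-s}(\ex^{Ks}-1)\,ds=g(tr).
\]

We prove $(\mathrm A_n)$ and $(\mathrm B_n)$ by an inner induction on the number $m$ of edges outside the base. For each $m$ we prove $(\mathrm A_n)$ for all configurations with that value of $m$, and then $(\mathrm B_n)$.

\medskip\noindent\emph{Proof of $(\mathrm A_n)$.}
If $m=0$ then $Z(H)=Z(G)$, and if $H$ has a loop then $Z(H)=0$. Otherwise choose an edge $cw$ outside the base, with $c$ a hub, and remove it to obtain $\cH'$. In $\cH'$ the vertex $w$ is free or a hub. Put $\kappa=K$ or $\kappa=2$ accordingly. By \eqref{eq:edge} and the inner induction hypothesis,
\[
|Z(H)|\le(1+t\kappa)N(\cH')\le\ex^{t\kappa}N(\cH')=N(\cH).
\]

\noindent\emph{Proof of $(\mathrm B_n)$.} There are four cases.

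\smallskip\noindent\emph{Case 1: $w$ is a hub.}
At most one of $c,w$ lies in the base, so identifying them leaves the base unchanged up to isomorphism. It also preserves the ordinary vertices, their degrees, and the numbers of light and heavy edges. Thus $H/cw$ belongs to a configuration with the same $m$ and the same weight. Applying $(\mathrm A_n)$ to both configurations gives the bound $2N(\cH)$.

\smallskip\noindent\emph{Case 2: $w$ is free and adjacent to $c$.}
Then $H/cw$ has a loop, and the difference has modulus $|Z(H)|\le N(\cH)$.

\smallskip\noindent\emph{Case 3: $w$ is free, is not adjacent to $c$, and meets two parallel edges.}
Since the base is simple, one of these edges is light. Remove it to obtain $\cH'$, with multigraph $H'$. By Lemma~\ref{lem:identities},
\[
Z(H/cw)-Z(H)=(1-\tau)\bigl(Z(H'/cw)-Z(H')\bigr).
\]
By the inner induction hypothesis, the modulus is at most $\ex^tKN(\cH')\le KN(\cH)$.

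\smallskip\noindent\emph{Case 4: $w$ is free and its edges lead to distinct vertices $u_1,\dots,u_r$, all different from $c$.}
Order these vertices so that the first $\ell$ are ordinary and the last $h$ are hubs. Put $\alpha=t\ell$, $\beta=th$ and $N^-=N(\cH-w)$. Note that $\alpha+\beta+t\le4/9$. The configuration $\cH-w$ has at most $n-1$ ordinary vertices, and $u_1,\dots,u_\ell$ are free in it. We compare both $Z(H/cw)$ and $Z(H)$ with $Z(H-w)$.

Since $H/cw=(H-w)+cu_1+\dots+cu_r$, Lemma~\ref{lem:star} gives
\begin{equation}\label{eq:first}
|Z(H/cw)-Z(H-w)|\le(\ex^{K\alpha+2\beta}-1)N^- .
\end{equation}

For $Z(H)$ we use \eqref{eq:vertex}. If $j\le\ell$, promote $u_j$ in $\cH-w$. By Lemma~\ref{lem:promotion} the resulting configuration has weight at most $2N^-$, and we apply Lemma~\ref{lem:star} to it with the hub $u_j$. If $j>\ell$, then $u_j$ is already a hub and we apply Lemma~\ref{lem:star} to $\cH-w$. In both cases
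\[
|Z(Q_j)-Z(H-w)|\le f\bigl(t(j-1)\bigr)N^-,\qquad
f(s)=\begin{cases}2(\ex^{Ks}-1)&\text{if }s<\alpha,\\ \ex^{K\alpha+2(s-\alpha)}-1&\text{if }s\ge\alpha.\end{cases}
\]
The function $f$ is non-negative, and it is increasing on each interval $[t(j-1),tj)$. Therefore
\begin{align}
|Z(H)-Z(H-w)|&\le N^-\sum_{j=1}^rt\,\ex^{t(r-j)}f\bigl(t(j-1)\bigr)\le N^-\int_0^{\alpha+\beta}\ex^{\alpha+\beta-s}f(s)\,ds\notag\\
&=\Bigl(2\ex^\beta g(\alpha)+\ex^{K\alpha}(\ex^{2\beta}-\ex^\beta)-\ex^\beta+1\Bigr)N^- .\label{eq:second}
\end{align}
The right-hand sides of \eqref{eq:first} and \eqref{eq:second} add up to $U(\alpha,\beta)N^-$. Lemmas~\ref{lem:numbers} and~\ref{lem:promotion} now give
\[
|Z(H/cw)-Z(H)|\le U(\alpha,\beta)N^-\le KD(\alpha,\beta)N^-\le KN(\cH).
\]
This completes both inductions.
\end{proof}

\begin{restated}{thm:roots}
Let $G$ be a loopless graph of maximum degree at most $\Delta\ge1$. Every chromatic root $q$ of $G$ satisfies $|q-1|<\frac94\Delta$.
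\end{restated}
\begin{proof}
Parallel edges do not affect $P$, so we may assume that $G$ is simple. Suppose that $|q-1|\ge\frac94\Delta$. By Lemmas~\ref{lem:numbers} and~\ref{lem:induction}, $|Z(G)|\ge0.85\,|Z(G-w)|$ for every vertex $w$. Deleting the vertices one at a time gives $|Z(G)|\ge0.85^{|V(G)|}$. Hence $P(G,q)\ne0$.
\end{proof}

\section{Deterministic algorithms}

Given the zero-free region, it remains to compute the first terms of the expansion in Lemma~\ref{lem:clusters}. We follow the truncation argument of \cite{Bar,PR,CFFGL}.

\begin{restated}{thm:fptas}
Fix $\Delta\ge1$ and $q\in\mathbb Q[i]$ with $|q-1|>\frac94\Delta$. Then $P(G,q)$ admits an FPTAS on simple graphs of maximum degree at most $\Delta$.
\end{restated}
\begin{proof}
Let $\zeta_1,\dots,\zeta_n$ be the chromatic roots of $G$. Put $s_k=\sum_i(\zeta_i-1)^k$ and $\theta=9\Delta/(4|q-1|)<1$. By Theorem~\ref{thm:roots},
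\[
P(G,q)=(q-1)^n\exp\Bigl(-\sum_{k\ge1}\frac{s_k}{k(q-1)^k}\Bigr),
\]
and the terms with $k>m$ sum to at most $n\theta^m/(1-\theta)$ in modulus. This is below $\varepsilon/2$ for some $m=O(\log(n/\varepsilon))$. By the binomial theorem it suffices to compute $p_1(G),\dots,p_m(G)$.

By Lemma~\ref{lem:clusters}, only irreducible subgraphs with at most $m+1$ vertices contribute. Such a subgraph $\gamma$ has at most $\Delta(m+1)/2$ edges and is traced by a walk of length $2|\gamma|$. So all of them can be listed in time $\mathrm{poly}(n)\,\ex^{O(m)}$. For each one, \eqref{eq:psi} gives $\psi_\gamma$ modulo $x^{m+1}$ in time $\ex^{O(m)}$. Finally, we evaluate the exponential to within a factor $\ex^\eta$ with $|\eta|\le\varepsilon/2$. The total time is polynomial in $n/\varepsilon$.
\end{proof}

\section{The virial expansion}

Let $\Lambda\subset\mathbb R^d$ be a cube of volume $|\Lambda|$. For a connected graph $\gamma$ on $[k]$ put
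\[
I_\Lambda(\gamma)=\frac1{|\Lambda|}\int_{\Lambda^k}\prod_{ij\in E(\gamma)}W(x_i-x_j)\,dx_1\cdots dx_k .
\]
Keeping only the edges of a spanning tree shows that $I(\gamma)\le C^{k-1}$. By translation invariance and dominated convergence, $I_\Lambda(\gamma)\to I(\gamma)$ as $|\Lambda|\to\infty$.

\subsection{Virial coefficients as power sums}

Let $G_n$ be the following random graph on $[n]$. Choose $x_1,\dots,x_n$ independently and uniformly in $\Lambda$. Given these points, join each pair $ij$ independently with probability $W(x_i-x_j)$.

\begin{lemma}\label{lem:sampling}
Fix $\Lambda$ and $k\ge1$. With probability tending to $1$ as $n\to\infty$, the maximum degree of $G_n$ is at most $nC/|\Lambda|+n^{2/3}$. Moreover, in probability,
\[
\frac{|\Lambda|^k\,p_k(G_n)}{n^{k+1}}\longrightarrow-\frac k{(k+1)!}\sum_{\substack{\gamma\text{ on }[k+1]\\ \text{irreducible}}}(-1)^{|\gamma|}I_\Lambda(\gamma).
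\]
\end{lemma}
\begin{proof}
Given $x_i$, the degree of $i$ is binomial with $n-1$ trials and success probability at most $C/|\Lambda|$. Hoeffding's inequality and a union bound give the first claim.

Let $\inj(\gamma,G_n)$ be the number of injective homomorphisms from $\gamma$ to $G_n$, and compare the coefficients of $x^k$ in Lemma~\ref{lem:clusters}. Subgraphs with more than $k+1$ vertices contribute nothing. Those with at most $k$ vertices contribute $O_k(n^k)$ in total. Hence
\[
p_k(G_n)=-\frac k{(k+1)!}\sum_{\substack{\gamma\text{ on }[k+1]\\ \text{irreducible}}}(-1)^{|\gamma|}\inj(\gamma,G_n)+O_k(n^k).
\]
The mean of $\inj(\gamma,G_n)$ is $n(n-1)\cdots(n-k)\,I_\Lambda(\gamma)/|\Lambda|^k$. Its variance is $O_k(n^{2k+1})$, since maps with disjoint images give independent events. Chebyshev's inequality proves the second claim.
\end{proof}

\begin{restated}{thm:virial}
For every repulsive potential and every $k\ge1$ we have $|v_{k+1}|\le(9C/4)^k$. In particular, $\Rv\ge4/(9C)>1/(\ex C)$.
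\end{restated}
\begin{proof}
The graph $G_n$ has $n$ chromatic roots. By Theorem~\ref{thm:roots} and the degree bound in Lemma~\ref{lem:sampling}, with probability tending to $1$,
\[
|p_k(G_n)|\le n\Bigl(1+\frac94\Bigl(\frac{nC}{|\Lambda|}+n^{2/3}\Bigr)\Bigr)^k .
\]
So the limit in Lemma~\ref{lem:sampling} has modulus at most $(9C/4)^k$. As $|\Lambda|\to\infty$, this limit tends to $v_{k+1}$.
\end{proof}

\subsection{Comparison with the Mayer series}

For Theorem~\ref{thm:groeneveld} we need an upper bound on $\Rm$. The following is a variant of a bound of Penrose \cite{Pen}.

\begin{lemma}\label{lem:mayer}
For every repulsive potential and every $k\ge2$ we have $|b_k|\,\Rm^{k-1}\le2$.
\end{lemma}
\begin{proof}
Define $b_{k,\Lambda}$ like $b_k$, with $I_\Lambda$ in place of $I$, and let $f_\Lambda(\lambda)=\sum_kb_{k,\Lambda}\lambda^k$. Mayer's theorem \cite[Chapter~4]{Rue} is the identity of power series
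\begin{equation}\label{eq:mayer}
\ex^{|\Lambda|f_\Lambda(\lambda)}=\sum_{j\ge0}\frac{\lambda^j}{j!}\int_{\Lambda^j}\prod_{a<b}\bigl(1-W(x_a-x_b)\bigr)\,dx_1\cdots dx_j .
\end{equation}

For numbers $W_{ij}\in[0,1]$, the sum of $\prod_{ij\in E(\gamma)}(-W_{ij})$ over connected graphs $\gamma$ on $[k]$ is zero or has sign $(-1)^{k-1}$ \cite{Gro62}. Indeed, the sum is affine in each $W_{ij}$, and at values in $\{0,1\}$ it is the linear coefficient of a chromatic polynomial of degree $k$. It follows that $|b_{k,\Lambda}|\le|b_k|$, so $f_\Lambda$ is analytic for $|\lambda|<\Rm$.

The right-hand side of \eqref{eq:mayer} has modulus at most $\ex^{|\Lambda||\lambda|}$, so $\operatorname{Re}f_\Lambda(\lambda)\le|\lambda|$ on this disc. Since $f_\Lambda(0)=0$, Carath\'eodory's coefficient inequality gives $|b_{k,\Lambda}|r^k\le2r$ for all $r<\Rm$. Let $|\Lambda|\to\infty$ and $r\uparrow\Rm$.
\end{proof}

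\begin{restated}{thm:groeneveld}
We have $\Rv>\Rm$ for hard spheres in all sufficiently large dimensions. The same holds for $\phi/T$, for every bounded repulsive potential $\phi$ and all sufficiently large temperatures $T$.
\end{restated}
\begin{proof}
Fix $k\ge2$. Every tree $\gamma$ on $[k]$ has $I(\gamma)=C^{k-1}$. We claim that every other connected graph on $[k]$ has $I(\gamma)/C^{k-1}\to0$, as $d\to\infty$ or $T\to\infty$ respectively. To bound $I(\gamma)$, keep only a spanning tree and one further edge.

For $\phi/T$, the further edge contributes a factor of at most $\sup\phi/T$, which tends to $0$. For hard spheres, the ratio is at most the probability that $|X_1+\dots+X_j|\le1$. Here the $X_i$ are independent and uniform in the unit ball, and $j\ge2$ is the length of the tree path between the ends of the further edge. As $d\to\infty$ we have $|X_i|\to1$ in probability, and $\mathbb E\langle X_i,X_{i'}\rangle^2\le1/d$ for $i\ne i'$. So $|X_1+\dots+X_j|^2\to j$ in probability, which proves the claim.

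By Cayley's formula, $|b_k|/C^{k-1}\to k^{k-2}/k!$ in both regimes. Lemma~\ref{lem:mayer} then gives
\[
\limsup C\,\Rm\le\bigl(2\,k!/k^{k-2}\bigr)^{1/(k-1)} .
\]
This holds for every $k$, and the right-hand side tends to $1/\ex$ as $k\to\infty$. On the other hand, $C\,\Rv\ge4/9>1/\ex$ by Theorem~\ref{thm:virial}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} M.~Ab\'ert and T.~Hubai. Benjamini--Schramm convergence and the distribution of chromatic roots for sparse graphs. \emph{Combinatorica} 35, 2015.
\bibitem{Bar} A.~Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.
\bibitem{BBR} F.~Bencs, K.~Berrekkal and G.~Regts. Deterministic approximate counting of colorings with fewer than $2\Delta$ colors via absence of zeros. \emph{TheoretiCS} 5, 2026.
\bibitem{BR} F.~Bencs and G.~Regts. Improved bounds on the zeros of the chromatic polynomial of graphs and claw-free graphs. arXiv:2505.04366.
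\bibitem{Big} N.~Biggs. \emph{Algebraic Graph Theory}. Second edition, Cambridge University Press, 1993.
\bibitem{CFFGL} K.~Casel, P.~Fischbeck, T.~Friedrich, A.~G\"obel and J.~A.~G.~Lagodzinski. Zeros and approximations of Holant polynomials on the complex plane. arXiv:1905.03194.
\bibitem{FP} R.~Fern\'andez and A.~Procacci. Regions without complex zeros for chromatic polynomials on graphs with bounded degree. \emph{Combin. Probab. Comput.} 17, 2008.
\bibitem{FiP} P.~M.~S.~Fialho and A.~Procacci. On the zero-free region for the chromatic polynomial of claw-free graphs with and without induced square and induced diamond. arXiv:2601.06918.
\bibitem{Gro62} J.~Groeneveld. Two theorems on classical many-particle systems. \emph{Phys. Lett.} 3, 1962.
\bibitem{Gro67} J.~Groeneveld. \emph{Estimation methods for Mayer's graphical expansions}. PhD thesis, University of Amsterdam, 1967.
\bibitem{Jac} B.~Jackson. Zeros of chromatic and flow polynomials of graphs. \emph{J. Geom.} 76, 2003.
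\bibitem{JKT} S.~Jansen, T.~Kuna and D.~Tsagkarogiannis. Virial inversion and density functionals. \emph{J. Funct. Anal.} 284, 2023.
\bibitem{JPR} M.~Jenssen, V.~Patel and G.~Regts. Improved bounds for the zeros of the chromatic polynomial via Whitney's Broken Circuit Theorem. \emph{J. Combin. Theory Ser. B} 169, 2024.
\bibitem{KP} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103, 1986.
\bibitem{LP} J.~L.~Lebowitz and O.~Penrose. Convergence of virial expansions. \emph{J. Math. Phys.} 5, 1964.
\bibitem{MP} M.~Michelen and W.~Perkins. Analyticity for classical gasses via recursion. \emph{Comm. Math. Phys.} 399, 2023.
\bibitem{PR} V.~Patel and G.~Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.} 46, 2017.
\bibitem{Pen} O.~Penrose. Convergence of fugacity expansions for fluids and lattice gases. \emph{J. Math. Phys.} 4, 1963.
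\bibitem{PT} E.~Pulvirenti and D.~Tsagkarogiannis. Cluster expansion in the canonical ensemble. \emph{Comm. Math. Phys.} 316, 2012.
\bibitem{RT} S.~Ramawadh and S.~J.~Tate. Virial expansion bounds through tree partition schemes. Preprint, 2015.
\bibitem{RS} G.~F.~Royle and A.~D.~Sokal. Linear bound in terms of maxmaxflow for the chromatic roots of series-parallel graphs. \emph{SIAM J. Discrete Math.} 29, 2015.
\bibitem{Rue} D.~Ruelle. \emph{Statistical Mechanics: Rigorous Results}. Benjamin, 1969.
\bibitem{Sok} A.~D.~Sokal. Bounds on the complex zeros of (di)chromatic polynomials and Potts-model partition functions. \emph{Combin. Probab. Comput.} 10, 2001.
\end{thebibliography}

\end{document}
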